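\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ER}{\exists\mathbb{R}}
\newcommand{\ball}[1]{\langle #1\rangle}
\newenvironment{num}{\begin{enumerate}[\rm (a)]}{\end{enumerate}}
\newenvironment{conds}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}

\title[Lorentzian root systems of Coxeter groups]{The realization problem for Lorentzian root systems of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

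\begin{document}

\begin{abstract}
We study the problem of deciding which Coxeter groups have a root system in a Lorentzian space, and so act as discrete reflection groups on a real hyperbolic space. For right-angled Coxeter groups, we prove that the problem is complete for the existential theory of the reals. This holds in each fixed dimension at least four, and also when the dimension is unrestricted. The cause is a universality theorem: every compact basic semialgebraic set defined over the integers, and in particular every finite simplicial complex, is homeomorphic to the entire moduli space of root systems of signature $(4,1)$ of some right-angled Coxeter group.
\end{abstract}

\maketitle

\renewcommand*\contentsname{Table of Contents}
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank. It has one abstract root system, but usually many root systems realized in real quadratic spaces. The Tits cones and imaginary cones which Dyer and Gimenez \cite{DG} attach to the Brink-Howlett groupoids of $W$ depend on the choice of realization, and so can the oriented matroid of the roots \cite{DW}. It is natural to ask which realizations exist, and what kind of space they form.

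For positive semidefinite forms, the answer is the classification of finite and affine Coxeter groups. The next case is that of signature $(d,1)$. There $W$ is the reflection group of a Coxeter polyhedron in hyperbolic space $\HH^d$, and its imaginary cone and limit roots can be studied through Kleinian groups (see \cite{DHR}). The existence question becomes the classical problem of realizing an abstract Coxeter group as a hyperbolic reflection group \cite{Vin}.

For polyhedra of finite volume in $\HH^3$, Andreev's theorem \cite{And} solves this problem by combinatorial conditions. In higher dimensions there are obstructions and there are constructions. Felikson and Tumarkin \cite{FT} found word hyperbolic Coxeter groups which are not reflection groups in any $\HH^d$. Recent realizations of particular right-angled groups are given in \cite{Dou} and \cite{DLMR}.

This paper determines the complexity of the problem for right-angled groups. Deciding whether such a group is a reflection group in $\HH^4$, or in some $\HH^d$, is exactly as hard as deciding whether a system of polynomial equations has a real solution. Thus no efficiently checkable analogue of Andreev's conditions characterizes hyperbolic reflection groups beyond dimension three, unless $\mathrm{P}=\mathrm{NP}$. We also show that the space of all realizations in $\HH^4$ can be any finite simplicial complex, and that every real algebraic number is needed to write realizations down.

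The models for these results are Mn\"ev's universality theorem for oriented matroids \cite{Mn} and its version for Euclidean $4$-polytopes \cite{RZ}. Two later results are closest to ours. Kapovich and Millson \cite{KM} use Coxeter groups to prove local universality for representation schemes, but their representations are not discrete and faithful. Adiprasito, Padrol and Theran \cite{APT} prove universality for inscribed (that is, ideal hyperbolic) polytopes, but their dimension grows with the input and their dihedral angles are not prescribed. Recognition of intersection graphs of unit balls in a fixed dimension is also known to be hard \cite{KaMu}. In our setting the Coxeter graph prescribes neither radii nor dimension, and both have to be controlled through orthogonality and disjointness alone.

\section{Overview of results}\label{s:1}

\subsection{Realized root systems}\label{def}
Let $\Gamma$ be a finite simple graph with vertex set $S$. The \emph{right-angled Coxeter group} $W_\Gamma$ is generated by $S$, with relations $s^2=1$ for $s\in S$ and $st=ts$ for adjacent $s,t$.

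Let $V$ be a real vector space with a symmetric bilinear form $B$. A \emph{realization} of $\Gamma$ in $V$ is a family $(\alpha_s)_{s\in S}$ in $V$ such that:
\begin{conds}
\item $B(\alpha_s,\alpha_s)=1$ for all $s$;
\item $B(\alpha_s,\alpha_t)=0$ if $s,t$ are adjacent;
\item $B(\alpha_s,\alpha_t)\leq -1$ if $s,t$ are distinct and not adjacent;
\item no non-trivial linear combination of the $\alpha_s$ with non-negative coefficients is zero.
\end{conds}
These are exactly the families of simple roots of based root systems of $(W_\Gamma,S)$, in the sense of \cite[\S\S1--2]{DG}. We apply graph-theoretic terms to the roots $\alpha_s$ as well as to the vertices $s$.

\subsection{Lorentzian moduli spaces}
A \emph{Lorentzian space} is one isomorphic to $\R^{d,1}$ for some $d$. Let $\M_d(\Gamma)\subseteq\R^{S\times S}$ be the set of Gram matrices of realizations of $\Gamma$ in $\R^{d,1}$. These semialgebraic sets increase with $d$. They are constant for $d\geq |S|$, since the simple roots and one vector of negative norm span a Lorentzian subspace.

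The following standard fact gives their geometric meaning. Its proof is recalled in Section \ref{s:2}.

\begin{prop}\label{refl}
The set $\M_d(\Gamma)$ is non-empty if and only if $W_\Gamma$ is isomorphic to a discrete group of isometries of $\HH^d$ generated by reflections.
\end{prop}

\subsection{Polynomial systems}\label{sys}
By a \emph{system}, we mean a finite list of constraints on real variables $x_1,\ldots,x_n$, each of one of the forms
\[
x_i=1,\qquad x_i+x_j=x_k,\qquad x_ix_j=x_k,\qquad x_i\geq 0.
\]
Its \emph{size} is the number of variables plus the number of constraints.

Consider a compact set defined by finitely many equations $f=0$ and inequalities $g\geq0$, for integer polynomials $f,g$. Introducing a variable for each step in the evaluation of these polynomials shows that the set is homeomorphic, by a coordinate projection, to the solution set of a system.

The main result of the paper is the following. It is proved in Section \ref{s:5}.

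\begin{thm}\label{main}
Suppose given a system of size $\ell$ and a positive integer $M$ such that the solution set $X$ of the system lies in $[-M,M]^n$. One can construct, in time polynomial in $\ell+M$, a graph $\Gamma$ with the following properties.
\begin{num}
\item For each $d\geq4$ there is a continuous map $\rho\colon\M_d(\Gamma)\to X$. Its coordinates are rational functions over $\Q$ of the Gram matrix, and they do not depend on $d$.
\item The map $\rho\colon \M_4(\Gamma)\to X$ is a homeomorphism.
\end{num}
In particular, $\M_4(\Gamma)$ is a retract of $\M_d(\Gamma)$ for $d\geq 4$, and these spaces are empty if and only if $X$ is empty.
\end{thm}

\subsection{The realization problem}
The class $\ER$ consists of the decision problems which reduce in polynomial time to the solvability over $\R$ of a finite set of integer polynomial equations and inequalities. One has $\mathrm{NP}\subseteq\ER\subseteq\mathrm{PSPACE}$; see \cite{AAM} for background.

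\begin{thm}\label{complete}
Each of the following problems, with a finite graph $\Gamma$ as input, is $\ER$-complete.
\begin{num}
\item For fixed $d\geq4$: is $W_\Gamma$ isomorphic to a discrete reflection group of $\HH^d$?
\item Is $W_\Gamma$ isomorphic to a discrete reflection group of $\HH^d$ for some $d$?
\item For fixed $q\geq1$: does $W_\Gamma$ have a based root system in $\R^{p,q}$ for some $p$?
\end{num}
\end{thm}

\begin{cor}\label{cor}
\begin{num}
\item For each finite simplicial complex $Y$ there is a graph $\Gamma$ such that $\M_4(\Gamma)$ is homeomorphic to $Y$ and is a retract of $\M_d(\Gamma)$ for all $d\geq 4$.
\item For each number field $F\subseteq\R$ there is a graph $\Gamma$ such that $\M_4(\Gamma)$ is a single point and, for every $d$, the entries of any matrix in $\M_d(\Gamma)$ generate a field containing $F$.
\end{num}
\end{cor}

\begin{remarks*}
(1) Theorem \ref{main}(b) describes the whole moduli space. It involves no passage to an open subset, a covering or a stable equivalence.

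(2) The groups we construct contain $\Z^2$, and their polyhedra have infinite volume. We do not determine the complexity of the realization problem for word hyperbolic groups, or for polyhedra of finite volume.
\end{remarks*}

\subsection{The construction}
We think of roots in $\R^{4,1}$ as balls in $\R^3$. Section \ref{s:3} builds a horizontal slab from a half-space and unit balls, and shows that it can be realized in only one way, whatever the dimension of the ambient Lorentzian space. The slab carries sockets. Each socket forces a further ball to rest on a fixed horizontal plane at a fixed point, but leaves its radius free.

The radii are our variables. Orthogonality of two resting balls fixes the product of their radii. A common orthogonal ball imposes a linear equation on the radii. Section \ref{s:4} encodes an arbitrary system by relations of these two kinds.

\section{Background on Lorentzian root systems}\label{s:2}

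\begin{proof}[Proof of Proposition \ref{refl}]
Suppose given a realization in $\R^{d,1}$. The reflections in its roots generate a copy of $W_\Gamma$ preserving $\HH^d$. By \ref{def}(iv), the open chamber $\{v\mid B(v,\alpha_s)>0\text{ for all }s\}$ is non-empty. Its translates by distinct elements of $W_\Gamma$ are disjoint, so the group is discrete.

Conversely, a discrete reflection group of $\HH^d$ is a Coxeter group, generated by the reflections in the walls of a fundamental polyhedron \cite{Vin}. Radcliffe \cite{Rad} proved that any two Coxeter generating sets of $W_\Gamma$ differ by an automorphism. So if the group is isomorphic to $W_\Gamma$, then the outward unit normals of the walls form a realization of $\Gamma$.
\end{proof}

\subsection{}
A \emph{square} of $\Gamma$ is an induced cycle of length four. Part (a) of the next lemma is the familiar fact that a square gives a cusp; see for instance \cite{RS}.

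\begin{lem}\label{square}
Let $V$ be a Lorentzian space.
\begin{num}
\item Suppose that $\alpha,\beta,\alpha',\beta'$, in this cyclic order, form a square in a realization in $V$. Then $B(\alpha,\alpha')=B(\beta,\beta')=-1$, and $\alpha+\alpha'=\lambda(\beta+\beta')$ for some $\lambda>0$.
\item Suppose that $(x_i)$ spans a Lorentzian space $V'$, and that $(y_i)$ is a family in $V$ with the same Gram matrix. Then $x_i\mapsto y_i$ extends to an isometric embedding $V'\to V$.
\end{num}
\end{lem}

\begin{proof}
We prove (a). The vectors $\alpha+\alpha'$ and $\beta+\beta'$ are non-zero, orthogonal to each other, and of non-positive norm. In a Lorentzian space, this forces them to be isotropic and proportional. The factor is positive by \ref{def}(iv).

In (b), the span of the $y_i$ contains a vector of negative norm, so it is non-degenerate. Hence the linear relations among the $y_i$, like those among the $x_i$, form the kernel of the Gram matrix.
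\end{proof}

\subsection{Balls}\label{balls}
Let $V_0=\R^3\oplus\R\oplus\R$, with the form
\[
B\bigl((c,s,t),(c',s',t')\bigr)=c\cdot c'+st'+s't
\]
of signature $(4,1)$. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. We call the third coordinate the \emph{height}. We identify the ball of centre $c$ and radius $r$, and the half-space of non-positive height, with the unit vectors
\[
\ball{c,r}:=\frac1r\Bigl(c,1,\frac{r^2-|c|^2}{2}\Bigr),\qquad \s\relax:=(-e_3,0,0)
\]
respectively. Then
\begin{equation}\label{ip}
B(\ball{c,r},\ball{c',r'})=\frac{r^2+r'^2-|c-c'|^2}{2rr'},\qquad B(\sigma,\ball{c,r})=-\frac{c\cdot e_3}{r}.
\end{equation}
So two balls have product $0$ when their boundaries are orthogonal, and product at most $-1$ when their interiors are disjoint. Any family consisting of $\sigma$ and balls satisfies \ref{def}(iv), as one sees from the middle coordinate.

For $z\in\R^2$ and $h\in\R$, set
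\[
\xi_h(z):=\Bigl((z,h),1,-\frac{|z|^2+h^2}{2}\Bigr),\qquad \pi_h:=(e_3,0,-h).
\]
The vector $\xi_h(z)$ is isotropic, and $\pi_h$ is a unit vector orthogonal to it. The ball of radius $r$ which \emph{rests at} $z$ on the plane of height $h$ is
\begin{equation}\label{rest}
\ball{(z,h+r),r}=\pi_h+r^{-1}\xi_h(z).
\end{equation}
For real $\kappa,\kappa'$, one has
\begin{equation}\label{pencilip}
B\bigl(\pi_h+\kappa\xi_h(z),\,\pi_h+\kappa'\xi_h(z')\bigr)=1-\tfrac12\kappa\kappa'|z-z'|^2 .
\end{equation}

\begin{lem}\label{pencil}
Consider a realization in a Lorentzian space containing $V_0$. Suppose that its roots include $\beta_\pm=\ball{(z\pm e_1,h),1}$ and $\beta=\ball{(z,h-1),1}$. Let $\alpha\neq\beta$ be a root which is adjacent to $\beta_+$ and $\beta_-$ but not to $\beta$. Then $\alpha=\pi_h+\kappa\xi_h(z)$ for some $\kappa>-1$.
\end{lem}

\begin{proof}
The roots $\alpha,\beta_+,\beta,\beta_-$ form a square. We have $\beta_++\beta_-=2\xi_h(z)$ and $\beta=\xi_h(z)-\pi_h$. Lemma \ref{square}(a) gives the assertion, with $\kappa=2\lambda-1$.
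\end{proof}

\section{A root system which is rigid in every dimension}\label{s:3}

\subsection{The slab}\label{slab}
Call a point of $\Z^2$ \emph{even} or \emph{odd} according to the parity of the sum of its coordinates. Put $h(p)=0$ for even $p$ and $h(p)=1$ for odd $p$. Fix an odd integer $L\geq7$, and let
\[
P:=\{0,1,\ldots,L\}^2\setminus\{(0,L),(L,0)\}.
\]
Fix also a set $Z$ of odd points of $[3,L-3]^2$ at mutual distances at least $4$. Let $\Sigma\subseteq V_0$ consist of $\sigma$ and the following unit balls:
\begin{conds}
\item the \emph{slab} balls $a_p:=\ball{(p,h(p)),1}$, for $p\in P$;
\item for each $z\in Z$, the four balls $b_m:=\ball{(m,2),1}$ with $m=z\pm e_1,\,z\pm e_2$, which form the \emph{socket} at $z$;
\item two \emph{flanges}, namely the translates by $-\sqrt2e_1$ of the balls $a_{(0,y)}$ for $0\leq y\leq4$, and the translates by $\sqrt2e_1$ of the balls $a_{(L,y)}$ for $1\leq y\leq 5$.
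\end{conds}

The centres in (i)--(ii) are integer points with even coordinate sum, so their squared distances are even. The squared distance from a flange centre to any other centre is either $2$ or at least $4$. By \eqref{ip}, $\Sigma$ is therefore a realization of the graph $\Gamma_\Sigma$ whose edges are its orthogonal pairs. We call it the \emph{standard} realization.

Note that distinct roots $a_p,a_{p'}$ are adjacent exactly when each coordinate of $p-p'$ has absolute value at most $1$. Also, $\sigma$ is adjacent to $a_p$ exactly when $p$ is even.

\begin{prop}\label{rigid}
Suppose given a realization of $\Gamma_\Sigma$ in a Lorentzian space $V$. Then $V_0$ can be identified isometrically with a subspace of $V$ so that:
\begin{num}
\item all roots outside the flanges are equal to the standard ones;
\item if $\dim V=5$, the roots in the flanges are also equal to the standard ones.
\end{num}
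\end{prop}

\begin{proof}
In this proof, $\sigma$, $a_p$ and $b_m$ denote the roots of the given realization.

\emph{Step 1.} Call a triple $(p-e,p,p+e)$ in $P$, with $p$ odd and $e\in\{\pm e_1,\pm e_2\}$, a \emph{segment}. Its roots form a square with $\sigma$. So there is a number $c>0$, the \emph{ratio} of the segment, such that
\begin{equation}\label{seg}
a_{p-e}+a_{p+e}=c(\sigma+a_p),\qquad B(a_{p-e},a_{p+e})=B(\sigma,a_p)=-1 .
\end{equation}
Every odd point of $P$ is the midpoint of a segment.

Let $m$ be an even point of $[1,L-1]^2$. The four roots $a_{m\pm e_1},a_{m\pm e_2}$ form a square. Pairing with $\sigma$ shows that its factor $\lambda$ is $1$. Thus
\begin{equation}\label{cross}
a_{m+e_1}+a_{m-e_1}=a_{m+e_2}+a_{m-e_2},\qquad B(a_{m+e_i},a_{m-e_i})=-1 .
\end{equation}
Let $e,e'\in\{\pm e_1,\pm e_2\}$ be perpendicular, and let $c$ be the ratio of the segment $(m+e'-e,\,m+e',\,m+e'+e)$. Pairing \eqref{seg} for this segment with $a_{m-e}$ gives
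\begin{equation}\label{knight}
B(a_{m+e+e'},a_{m-e})=-c .
\end{equation}
Pairing \eqref{cross} with $a_{m+e+e'}$ shows that the left side of \eqref{knight} is unchanged when $e$ and $e'$ are exchanged. Hence the four segments which bound the region $m+[-1,1]^2$ have equal ratios.

The segments are the edges of two square grids, with vertex sets $\{0,2,\ldots,L-1\}^2$ and $\{1,3,\ldots,L\}^2$. The regions just considered are the faces of these grids. So the ratio is constant on each grid.

\emph{Step 2.} We show that both constants are $2$. Let $f_y$ be the root of the left flange which is adjacent to $a_{(0,y)}$. The square $\sigma,f_0,f_1,f_2$ gives $B(\sigma,f_1)=-1$. For $y=0$ and $y=2$, the square $f_1,f_y,a_{(0,y)},a_{(0,1)}$ gives $B(f_1,a_{(0,y)})=-1$. Now pair the equation
\[
a_{(0,0)}+a_{(0,2)}=c(\sigma+a_{(0,1)})
\]
with $f_1$. This gives $c=2$ for the first grid. The right flange gives $c=2$ for the second grid in the same way.

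\emph{Step 3.} Let $m,e,e'$ be as in Step 1. Pair \eqref{seg}, for the segment used there, with $a_{m-e-e'}$. Using \eqref{seg} and \eqref{knight}, we get
\[
-1+B(a_{m+e+e'},a_{m-e-e'})=2(0-2).
\]
So opposite corners of $m+[-1,1]^2$ have product $-3$.

Let the \emph{block} of $m$ consist of $\sigma$ and the nine roots $a_p$ with $p\in m+[-1,1]^2$. Every entry of its Gram matrix has now been determined, so this matrix is the same as in the standard realization.

Suppose that $m'=m+e+e'$ also lies in $[1,L-1]^2$. The blocks of $m$ and $m'$ share $\sigma$ and the four orthonormal roots $a_m,a_{m+e},a_{m+e'},a_{m'}$. The projection of $\sigma$ to the span of these four has norm $2$, so $\sigma$ is not in that span. Hence the five shared roots span $V_0$ in the standard realization.

By Lemma \ref{square}(b), each block determines an isometric embedding $V_0\to V$, and the embeddings for $m$ and $m'$ agree. The even points of $[1,L-1]^2$ are connected by such diagonal steps, and their blocks contain all the $a_p$. We may therefore identify $V_0$ with a subspace of $V$ so that $\sigma$ and all the $a_p$ are standard.

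\emph{Step 4.} Consider a socket. By Lemma \ref{pencil}, applied to $a_{m\pm e_1}$ and $a_m$, each of its roots has the form $b_m=\pi_1+\kappa_m\xi_1(m)$ with $\kappa_m>-1$. The four roots form a square. For two adjacent ones we have $|m-m'|^2=2$ and product $0$. For two opposite ones we have $|m-m'|^2=4$ and product $-1$. In both cases, \eqref{pencilip} gives $\kappa_m\kappa_{m'}=1$. Hence all the $\kappa_m$ are $1$, which proves (a).

\emph{Step 5.} Assume that $V=V_0$. For $0\leq y\leq 3$, Lemma \ref{square}(a) gives
\[
f_y+a_{(0,y+1)}=\lambda(a_{(0,y)}+f_{y+1}).
\]
As in Step 2, $B(\sigma,f_1)=B(\sigma,f_3)=-1$. So pairing with $\sigma$ gives $\lambda=1$. Thus $\nu:=f_y-a_{(0,y)}$ is independent of $y$, and
\[
B(\nu,\nu)=2,\qquad B(\nu,\sigma)=0,\qquad B(\nu,a_{(0,y)})=-1\quad(0\leq y\leq 4).
\]
The vectors $\sigma$ and $a_{(0,y)}$ span the hyperplane $(e_1,0,0)^\perp$. These equations therefore determine $\nu$ up to the reflection in $(e_1,0,0)$. One choice is the standard one. The other makes $f_0$ the unit ball with centre $(\sqrt2,0,0)$. This ball has positive product with $a_{(2,0)}$, which is impossible. The same argument applies to the right flange, and (b) follows.
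\end{proof}

\section{Patterns of resting balls}\label{s:4}

\subsection{Patterns}\label{pattern}
A \emph{pattern} consists of a finite set of points of $\Q^2$, called \emph{sites}, a simple graph on the sites, and a set of \emph{cells}. A cell is a family of five sites $(z_0;z_1,z_2,z_3,z_4)$, where $z_1,\ldots,z_4$ are the corners of a Euclidean square in cyclic order and $z_0$ is its centre.

A \emph{solution} of the pattern assigns a radius $r_z>0$ to each site $z$, so that:
\begin{conds}
\item $2r_zr_{z'}=|z-z'|^2$ if $z,z'$ are adjacent;
\item $4r_zr_{z'}\leq|z-z'|^2$ if $z,z'$ are distinct and not adjacent;
\item $r_{z_1}+r_{z_3}=r_{z_2}+r_{z_4}$ for each cell.
\end{conds}
Let $v_z$ be the ball of radius $r_z$ resting at $z$ on the plane of height $0$. By \eqref{pencilip}, condition (i) says that $v_z$ and $v_{z'}$ are orthogonal, and (ii) says that their interiors are disjoint.

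For a cell, the vectors $\xi_0(z_0),\ldots,\xi_0(z_3)$ form a basis of $\pi_0^\perp$, since $z_0,\ldots,z_3$ lie on no circle or line. Further,
\begin{equation}\label{xirel}
\xi_0(z_1)+\xi_0(z_3)=\xi_0(z_2)+\xi_0(z_4).
\end{equation}
We have $r_zv_z=r_z\pi_0+\xi_0(z)$. So if (iii) holds, the five vectors $v_{z_i}$ span a hyperplane of $V_0$, which depends continuously on the radii. There is then at most one ball orthogonal to all five. If it exists, we call it the \emph{lid} of the cell.

We say that a solution is \emph{clear} if each cell has a lid, and each lid lies above height $1$ and is disjoint from all other lids and from all $v_z$ with $z$ not in its cell.

\begin{prop}\label{encode}
Let a system and an integer $M$ be given as in Theorem \ref{main}. In time polynomial in $\ell+M$, one can construct a positive integer $D$ and a pattern with at least two sites, including distinguished sites $w_1,\ldots,w_n$, such that:
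\begin{num}
\item the map $r\mapsto\bigl(D(r_{w_i}/32-1)\bigr)_{i=1}^n$ is a homeomorphism from the set of solutions onto $X$;
\item every solution is clear, and has all its radii at most $33$;
\item the sites lie in $(25D)^{-1}\Z^2$, at mutual distances at least $1$;
\item $D$ and the coordinates of the sites are bounded by a polynomial in $\ell+M$.
\end{num}
\end{prop}

The construction occupies \ref{small}--\ref{layout}. The reduction to addition and inversion on a small range follows the approach of \cite{AAM}. The removal of crossings by three additions is from \cite{DKMR}.

\subsection{Small variables}\label{small}
Let $D=CM$, where $C\geq4$ is an absolute integer constant to be chosen later. Put $\varepsilon=1/D$ and $u_i=\varepsilon x_i$. We rewrite the system using constraints of the forms
\begin{equation}\label{normal}
u+u'=u'',\qquad (1+u)(1+u')=1,\qquad u=0,\qquad u=\varepsilon,\qquad u\leq0 .
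\end{equation}
With auxiliary variables, the first and third forms express sums, differences, negatives and halves. The second expresses the function $\iota(u):=(1+u)^{-1}-1$. Squares are then obtained from the identity
\[
-u^2=\iota\bigl(\tfrac12(\iota(u)+\iota(-u))\bigr).
\]
The constraint $x_ix_j=x_k$ is equivalent to
\[
(u_i+u_j)^2-(u_i-u_j)^2=(\varepsilon+u_k)^2-(\varepsilon-u_k)^2 .
\]

In this way each constraint of the system is replaced by a bounded number of constraints \eqref{normal}. Any real solution of the new list gives a point $x\in X$. Conversely, for $x\in X$ the quantities to be squared have absolute value at most $2M\varepsilon\leq\frac12$. So $x$ extends uniquely and continuously to a solution of the new list. In that solution every variable is $O(1/C)$, with an absolute implied constant.

\subsection{Planarity}\label{planar}
Form the graph with a vertex for each variable, a vertex for each constraint, and an edge for each occurrence of a variable in a constraint. We also allow edges between two variable vertices, and read them as equalities. Edges can then be subdivided freely.

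Draw the graph in the plane with polynomially many simple crossings. At each crossing, put variable vertices $a,b,a',b'$, in this cyclic order, on the four half-edges. Replace the crossing itself by a new variable $s$ and the constraints
\[
a+b=s,\qquad a'+b=s,\qquad a+b'=s .
\]
These say that $a'=a$, $b'=b$ and $s=a+b$. They can be drawn without crossings, with $s$ in the middle, because each involves two consecutive half-edges.

Finally, replace the variable vertices by trees, so as to obtain a simple planar graph of maximum degree at most $3$. We call it the \emph{network}. Its solutions still correspond homeomorphically to the points of $X$, and all their values are $O(1/C)$.

\subsection{Wires, pins and modules}\label{modules}
The \emph{value} of a site of radius $r$ is $r/32-1$.

A \emph{wire} is obtained from a path in the square grid with vertex set $80\Z^2$. It has a site, called a \emph{node}, at each vertex of the path. It also has a site, called a \emph{link}, at the midpoint of each edge, adjacent to the two nodes of that edge. The equations \ref{pattern}(i) for a wire say that all its nodes have the same value $u$, and that all its links have radius $25/(1+u)$.

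To \emph{pin} a site $z$ to a number $t>0$, add the two \emph{small} sites $z+\frac{t}{25}(8,6)$ and $z+\frac t{25}(6,8)$, and make the three sites mutually adjacent. The three equations \ref{pattern}(i) have a unique positive solution. In it, $r_z=t$ and both small sites have radius $2t/25$.

Each constraint \eqref{normal} is represented by a \emph{module}. This is a pattern with one \emph{terminal} in $80\Z^2$ for each occurrence of a variable in the constraint.
\begin{enumerate}[\rm (A)]
\item For $u+u'=u''$, the terminals for $u,u',u''$ are $(0,0)$, $(80,80)$, $(80,0)$ respectively. Add the site $(0,80)$ pinned to $32$, and the site $(40,40)$ pinned to $12$. These five sites form a cell.
\item For $(1+u)(1+u')=1$, take the sites $(32k,32k)$ for $0\leq k\leq5$, with consecutive ones adjacent. The first and last are the terminals.
\item For $u=0$ or $u=\varepsilon$, pin the terminal $(0,0)$ to $32$ or to $32(1+\varepsilon)$ respectively.
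\item For $u\leq0$, take the terminal $(0,0)$ and a non-adjacent site $(64,0)$ pinned to $32$. We call these two sites a \emph{critical pair}.
\end{enumerate}
In each case, consider the equations \ref{pattern}(i) and (iii), together with the inequality \ref{pattern}(ii) for a critical pair. They can be satisfied exactly when the values of the terminals satisfy the constraint, and they then determine the other radii continuously. In (B), for example, consecutive radii have product $32^2$, and the number of steps is odd.

\subsection{Layout}\label{layout}
A planar graph of maximum degree at most $4$ can be drawn in polynomial time in a square grid of polynomial size, with its edges as internally disjoint grid paths \cite{TT}. Take such a drawing of the network in the grid $80\Z^2$, and magnify it by a sufficiently large absolute integer.

Replace each constraint vertex by a translate of its module. Attach to each terminal a horizontal \emph{access wire} of two edges. It points to the left from the terminal $(0,0)$, and to the right from every other terminal. Reroute the incoming paths, inside a bounded neighbourhood of the module, to the ends of the access wires. For (A), either cyclic order of the three paths can be accommodated, since the constraint is symmetric in $u$ and $u'$. Turn all the paths into wires.

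The magnification allows us to arrange that every site at distance less than $160$ from a site of a module belongs to that module or to its access wires. Let $w_i$ be a node representing the variable $u_i$. If there are fewer than two sites, add a distant module for $u=0$.

\begin{proof}[Proof of Proposition \ref{encode}]
Parts (c) and (d), and the bound on the running time, follow from the construction.

By \ref{modules}, a solution of the pattern gives a solution of the network, and is determined by it. Conversely, a solution of the network gives radii, depending continuously on it, which satisfy \ref{pattern}(i), (iii) and the inequalities for the critical pairs. It remains to prove the other inequalities \ref{pattern}(ii), and (b), for these radii.

Consider first the \emph{reference configuration}, in which $\varepsilon$ and the values of all variables are set equal to $0$. Here links have radius $25$, centres of cells have radius $12$, and small sites have radius at most $2.56$. All other sites have radius $32$.

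For non-adjacent pairs of sites which are not critical, the inequality $|z-z'|^2>4r_zr_{z'}$ holds by the following table. In it, terminals and the pinned corner in (A) count as nodes.
\[
\begin{array}{l|c|c}
\text{pair of sites}&|z-z'|^2\ \text{is at least}&4r_zr_{z'}\ \text{is at most}\\ \hline
\text{two nodes}&6400&4096\\
\text{two links}&3200&2500\\
\text{centre and corner of a cell}&3200&1536\\
\text{at least one small site}&700&328\\
\text{any other pair}&6208&4096
\end{array}
\]
For the fourth row, note that a small site is within $12.8$ of the site it pins. That site is at distance at least $40$ from all other sites which are not small, and at least $56$ from all other pinned sites. The minimum in the last row is attained by $(32,32)$ and the link $(-40,0)$ at a module (B).

Next, consider the ball of radius $\sqrt{4480}<67$ whose centre is at height $80$ above the centre of a cell. Take a ball of radius $r$ resting at squared distance $\delta$ from the centre of the cell. The two balls are orthogonal if $\delta+1920=160r$, and they are disjoint if $\delta+1920>294r$.

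The equality holds for $(\delta,r)=(0,12)$ and $(3200,32)$. So this ball is the lid of the cell. The inequality holds for small sites. It also holds for all remaining sites outside the cell, since these have $\delta\geq8000$ and $r\leq32$. The lid lies above height $13$. Distinct lids have centres at least $160$ apart, so they are disjoint.

Modulo $80\Z^2$, the balls of the reference configuration come from a fixed finite list. Hence the gaps just established are bounded below by an absolute positive constant. For a solution of the network, the resting balls differ from the reference ones by $O(1/C)$ in centre and radius. By the continuity noted in \ref{pattern}, the lids exist for large $C$, and they tend uniformly to the reference lids as $C\to\infty$. So all the gaps persist if $C$ is a sufficiently large absolute constant. This proves (a) and (b).
\end{proof}

\section{Universality and complexity}\label{s:5}

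\subsection{The graph}\label{graph}
Take the pattern of Proposition \ref{encode}, and put $K=100D$. Multiplication by $K$ sends the sites into $2\Z^2$. Choose an odd vector $z_*\in\Z^2$ and an odd integer $L\geq 7$, both of polynomial size, such that the points $\bar z:=Kz+z_*$ lie in $[3,L-3]^2$ for all sites $z$. Form $\Sigma$ as in \ref{slab}, with a socket at each $\bar z$.

Let $\Gamma$ be obtained from $\Gamma_\Sigma$ by adding:
\begin{conds}
\item for each site $z$, a vertex $\alpha_z$ adjacent to the four vertices of the socket at $\bar z$;
\item an edge joining $\alpha_z$ and $\alpha_{z'}$ whenever the sites $z,z'$ are adjacent;
\item for each cell, a vertex $\gamma$ adjacent to the five vertices $\alpha_{z_i}$ of that cell.
\end{conds}
This graph is constructed in time polynomial in $\ell+M$.

\begin{proof}[Proof of Theorem \ref{main}]
We prove (a). Suppose given a realization of $\Gamma$ in a Lorentzian space $V$. By Proposition \ref{rigid}(a), we may assume that $V_0\subseteq V$ and that $\sigma$, the slab and the sockets are standard. Lemma \ref{pencil}, applied to $b_{\bar z\pm e_1}$ and $a_{\bar z}$, gives
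\[
\alpha_z=\pi_2+\kappa_z\xi_2(\bar z),\qquad\text{and hence}\qquad B(\sigma,\alpha_z)=-1-2\kappa_z .
\]
So $\kappa_z\geq0$. If $\kappa_z$ were $0$, then \eqref{pencilip} would give $B(\alpha_z,\alpha_{z'})=1$ for any other site $z'$, which is impossible. We may therefore define
\begin{equation}\label{radius}
r_z:=\frac1{K\kappa_z}=\frac{-2}{K\,(1+B(\sigma,\alpha_z))}>0 .
\end{equation}
By \eqref{pencilip},
\[
B(\alpha_z,\alpha_{z'})=1-\frac{|z-z'|^2}{2r_zr_{z'}} .
\]
Thus the $r_z$ satisfy \ref{pattern}(i) and (ii).

Let $\gamma$ be the root attached to a cell; it need not lie in $V_0$. Its orthogonality to $\alpha_{z_i}$ says that
\begin{equation}\label{lid}
K\,r_{z_i}\,B(\gamma,\pi_2)=-B(\gamma,\xi_2(\bar z_i)),\qquad 0\leq i\leq 4 .
\end{equation}
The right side is at least $1$, because $\xi_2(\bar z_i)$ is the average of two socket roots, neither of which is adjacent to $\gamma$. Hence $B(\gamma,\pi_2)>0$. The vectors $\xi_2(\bar z_i)$ satisfy the same relation as in \eqref{xirel}. So \eqref{lid} implies \ref{pattern}(iii).

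We have shown that $(r_z)$ is a solution of the pattern. Composing \eqref{radius} with the map of Proposition \ref{encode}(a) gives $\rho$. This proves (a).

We prove (b). Suppose that $V=V_0$ above. The image under $\rho$ determines the $r_z$, and hence the roots $\alpha_z$. The flanges are standard by Proposition \ref{rigid}(b). Each root $\gamma$ is a unit normal to the hyperplane spanned by its five neighbours, and its sign is fixed by $B(\gamma,\pi_2)>0$. So $\rho$ is injective on $\M_4(\Gamma)$.

It remains to construct a continuous right inverse. Let $x\in X$, and let $(r_z)$ be the corresponding solution of the pattern, which is clear. Apply the similarity $(z,h)\mapsto(Kz+z_*,Kh+2)$ to its resting balls and lids. Take the resulting balls as the roots $\alpha_z$ and $\gamma$, and take the standard realization of $\Gamma_\Sigma$. The conditions of \ref{def} hold among the roots of $\Sigma$, and also among the new roots. We check the mixed pairs.

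The balls $\gamma$ lie above height $K+2$, while $\Sigma$ lies at height at most $3$. The balls $\alpha_z$ lie at height at least $2$, while $\sigma$, the slab and the flanges lie at height at most $2$. So all these pairs have product at most $-1$. For a socket ball $b_m$, \eqref{ip} gives
\[
B(\alpha_z,b_m)=\frac{1-|m-\bar z|^2}{2Kr_z}.
\]
This is $0$ if $b_m$ belongs to the socket at $\bar z$. Otherwise $|m-\bar z|\geq K-1$. Since $r_z\leq33$, the product is then at most $-(K-2)/66<-1$.

Condition \ref{def}(iv) holds by \ref{balls}. We have thus obtained a realization of $\Gamma$ in $V_0$. Its Gram matrix depends continuously on $x$, and $\rho$ sends it to $x$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
By Proposition \ref{refl}, all three problems ask for a realization of $\Gamma$ in a non-degenerate space. In such a space, \ref{def}(iv) is equivalent to the existence of a vector having positive product with every $\alpha_s$. In (b) and (c) the dimension can be bounded linearly in $|S|$, since the roots lie in a non-degenerate subspace of dimension at most $2|S|$. So each problem is expressed by an existential formula of polynomial length, and lies in $\ER$.

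For hardness we use the following theorem of Abrahamsen, Adamaszek and Miltzow \cite{AAM}: it is $\ER$-complete to decide whether a list of equations of the forms $x=1$, $x+y=z$ and $xy=1$ has a solution with all variables in $[\frac12,2]$.

Given such a list, add variables equal to $1$, $\frac12$ and $2$. For each original variable $x$, add non-negative variables equal to $x-\frac12$ and $2-x$. The result is a system as in \ref{sys}, with $M=2$. By Theorem \ref{main}, its graph $\Gamma$ has a realization in $\R^{4,1}$ if the list has a solution in the given range. Otherwise $\Gamma$ has no realization in any Lorentzian space. This proves (a) and (b).

For (c), let $\Gamma'$ be the join of $\Gamma$ with $q-1$ copies of the edgeless graph on three vertices. That graph has a realization in $\R^{2,1}$, with all products of distinct roots equal to $-1$. So a Lorentzian realization of $\Gamma$ gives, by orthogonal sum, a realization of $\Gamma'$ in some $\R^{p,q}$.

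Conversely, take a realization of $\Gamma'$ in $\R^{p,q}$. The sum of the three roots in each copy has negative norm, and these $q-1$ sums are mutually orthogonal. Their orthogonal complement is Lorentzian and contains the roots of $\Gamma$. Thus (b) reduces to (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A simplicial complex with vertices $1,\ldots,n$ is homeomorphic to the compact subset of $\R^n$ defined by $x_i\geq0$, $\sum_i x_i=1$, and $\prod_{i\in I}x_i=0$ for each non-face $I$. So (a) follows from \ref{sys} and Theorem \ref{main}.

For (b), write $F=\Q(\theta)$. The set $\{\theta\}$ is defined by the minimal polynomial of $\theta$ and two rational bounds. Let $\Gamma$ be the graph given for this set by \ref{sys} and Theorem \ref{main}. Then $\M_4(\Gamma)$ is a point by Theorem \ref{main}(b). By Theorem \ref{main}(a), $\theta$ is a rational function over $\Q$ of the entries of any matrix in any $\M_d(\Gamma)$.
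\end{proof}

\end{document}
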